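\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\area}{area}
\title{Density of periodic trajectories in pseudo-integrable billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a billiard table bounded by arcs of confocal conics, every trajectory remains tangent to a caustic. When the table has reflex corners, the invariant surfaces can have higher genus and Poncelet's theorem fails. We prove that periodic trajectories are nevertheless dense in the phase space of every such table. More precisely, each open set is crossed by at least $cT^{2}$ periodic trajectories of length at most $T$ with distinct caustics. It follows that periodic trajectories are dense in every bounded polynomially integrable planar billiard. The proof rests on a closing lemma for $C^{1}$ curves of translation surfaces, whose only hypothesis is that one cohomological quantity does not vanish.
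\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{DR1}, Dragovi\'c and Radnovi\'c study billiards bounded by arcs of confocal conics with reflex corners, which they call pseudo-integrable. These billiards have a first integral, the caustic, but its level sets need not be tori. On one level set, periodic and nonperiodic trajectories can coexist. Deciding which caustics carry a periodic trajectory is already a problem for a table made of two concentric half-disks, see \cite{DR2}.

Invariant surfaces of higher genus also occur in rational polygons, where periodic trajectories are well understood. Masur proves in \cite{Ma1,Ma2} that their directions are dense and that their number grows at least quadratically. Boshernitzan, Galperin, Kr\"uger and Troubetzkoy prove in \cite{BGKT} that they are dense in the phase space. These results use the fact that all the invariant surfaces of a rational polygon are rotations of one translation surface. For a confocal table, the translation surface changes with the caustic. It describes a curve in moduli space whose coordinates are elliptic integrals.

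Previous work on such curves concerns almost every parameter. Minsky and Weiss prove in \cite{MW} that unique ergodicity is typical along curves satisfying a positivity condition, which bears on all the invariant measures. Unique ergodicity for almost every caustic is proved by Fr\k{a}czek, Shi and Ulcigrai for an ellipse with a barrier \cite{FSU}, and by Fr\k{a}czek for nibbled ellipses \cite{Fr}. These statements say nothing about the countable set of caustics that carry periodic trajectories. To our knowledge, the density of periodic trajectories in pseudo-integrable billiards has remained open.

We prove density, together with a quadratic lower bound, for every confocal table. The table may have holes and slits. By the classification due to Bolotin, Bialy, Mironov and Glutsyuk \cite{Bo,BM,Gl}, confocal tables and rational polygons are the only bounded planar tables with a first integral polynomial in the velocity. The density of periodic trajectories is therefore settled for this whole class.

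\section{Statement of main results}

\begin{defn}
A \textit{confocal table} is a bounded connected open set $\Omega\subset\mathbb{C}$ whose boundary is a finite union of compact arcs, its \textit{sides}, that meet only at their endpoints, its \textit{corners}. All the sides lie on curves of one of the following families.
\begin{itemize}
\item[(E)] The ellipses and hyperbolas with two given foci, and their two axes.
\item[(P)] The parabolas with a given focus and axis, this axis, and the perpendicular to the axis through the focus.
\item[(C)] The circles with a given center, and the lines through this center.
\end{itemize}
\end{defn}

The phase space of the billiard is $\Omega\times\mathbb{S}^{1}$. Periodic trajectories are required to avoid the corners and to meet the sides transversally. Apart from degenerate cases, the lines carrying the segments of a trajectory are tangent to one conic of the family, its \textit{caustic}. In case (P), a reflection in the perpendicular to the axis replaces this parabola by its mirror image, and we count the two as one caustic.

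Our main result extends the theorems of \cite{Ma1,Ma2,BGKT} quoted above to these tables.

\begin{thm}\label{thm:main}
Let $\Omega$ be a confocal table and let $\mathcal{U}$ be a nonempty open subset of its phase space. There is $c>0$ such that, for every large enough $T$, at least $cT^{2}$ periodic trajectories of length at most $T$, with pairwise distinct caustics, pass through $\mathcal{U}$.

In particular, periodic trajectories are dense in the phase space.
\end{thm}

A billiard is \textit{polynomially integrable} if its flow has a first integral that is polynomial in the velocity and nonconstant on unit vectors.

\begin{cor}\label{cor:poly}
In every bounded polynomially integrable planar billiard with piecewise $C^{2}$ boundary, periodic trajectories are dense in the phase space.
\end{cor}

We deduce Theorem \ref{thm:main} from a statement about arbitrary curves of translation surfaces.

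\begin{defn}
Let $S$ be a closed connected oriented surface, glued from finitely many triangles, with vertex set $\Sigma$. Let $J$ be a compact interval with nonempty interior. A \textit{$C^{1}$ curve of translation surfaces} $(X_{s})_{s\in J}$ assigns to each oriented edge a vector of $\mathbb{R}^{2}$, of class $C^{1}$ in $s$, so that each triangle becomes a nondegenerate positively oriented Euclidean triangle.

We identify every $X_{s}$ with $S$ by barycentric coordinates. The forms $dx$ and $dy$ of $X_{s}$ become closed forms $\alpha_{s}$ and $\beta_{s}$ on $S$ that are constant on each triangle. Their derivatives in $s$ are denoted by $\dot\alpha_{s}$ and $\dot\beta_{s}$. The \textit{flux} of the curve is
\[
F(s)=\int_{S}\dot\beta_{s}\wedge\beta_{s}.
\]
\end{defn}

\begin{thm}\label{thm:curve}
Let $(X_{s})_{s\in J}$ be a $C^{1}$ curve of translation surfaces whose flux vanishes nowhere. There is $c>0$ such that, for every large enough $T$, there are at least $cT^{2}$ parameters $s\in J$ for which $X_{s}$ has a horizontal cylinder of circumference at most $T$.
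\end{thm}

Applying the theorem to subintervals shows that the parameters with a horizontal cylinder are dense in $J$. For the rotations $X_{s}=e^{is}X$ of a fixed surface, the flux is the area and we recover Masur's lower bound. The condition of Minsky and Weiss asks that $\dot\beta_{s}$ have positive average along the horizontal flow for every invariant measure. The flux only involves the area measure, and this is why we can check our hypothesis for all confocal tables.

The remaining sections are arranged as follows.
\begin{itemize}
\item[-] Section 3 collects facts about cylinders and attaches curves of translation surfaces to a confocal table.
\item[-] Section 4 contains the closing lemma (Proposition \ref{prop:closing}) and the proof of Theorem \ref{thm:curve}.
\item[-] Section 5 shows that the flux of a confocal table has isolated zeroes, and concludes.
\end{itemize}

\section{Translation structures defined by confocal tables}

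\subsection{Cylinders}

We refer to \cite{MT,Vo} for background. Every point of $\Sigma$ counts as a singularity, even if its angle is $2\pi$. A \textit{saddle connection} is a geodesic segment that meets $\Sigma$ exactly at its ends. A \textit{cylinder} is a maximal open annulus of parallel closed geodesics that avoids $\Sigma$. Its \textit{holonomy} is the period of $(dx,dy)$ along a core curve.

Let $2\pi m$ be the sum of the angles at the singularities. We use three standard facts.
\begin{itemize}
\item[-] At most $3m$ saddle connections have pairwise disjoint interiors. Hence at most $3m$ cylinders are pairwise disjoint.
\item[-] Only finitely many cylinders have circumference below a given bound.
\item[-] If there is no horizontal saddle connection, every infinite horizontal half-leaf is dense.
\end{itemize}

Our supply of cylinders is the following theorem of Vorobets, which refines results of Masur \cite{Ma1} and Smillie \cite{Sm}.

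\begin{thm}[{\cite[Theorem 1.4]{Vo}}]\label{thm:Vo}
Let $X$ be a translation surface of area $A$ and let $0<\epsilon<1$. There are pairwise disjoint cylinders of $X$, of circumference at most $(8m/\epsilon)^{2^{3m-1}}\sqrt{A}$, whose union has area at least $(1-\epsilon)A$.
\end{thm}

\subsection{Curves of translation surfaces}

Let $(X_{s})_{s\in J}$ be a $C^{1}$ curve. The forms $\alpha_{s},\beta_{s},\dot\alpha_{s},\dot\beta_{s}$ have continuous piecewise affine local primitives, so they can be integrated along any path. We denote by $\|\cdot\|_{s}$ the supremum norm of a form in the metric of $X_{s}$.

Since $J$ is compact, there is $K\geq1$ such that, for all $s,\sigma\in J$, the identity $X_{s}\to X_{\sigma}$ is $K$-Lipschitz and
\[
\|\dot\alpha_{\sigma}\|_{s}\leq K,\qquad \|\dot\beta_{\sigma}\|_{s}\leq K.
\]
Moreover, $\|\dot\beta_{\sigma}-\dot\beta_{s}\|_{s}$ tends to zero with $|\sigma-s|$, uniformly on $J$. Core curves are not contractible in $S$, so the circumferences of all cylinders of all the $X_{s}$ have a common lower bound $\ell_{0}>0$.

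On $X_{s}$, write $\dot\beta_{s}=\psi_{s}\,dx+\chi_{s}\,dy$. The horizontal flow preserves the area. By Birkhoff's theorem, the forward time average $\phi_{s}$ of $\psi_{s}$ along this flow exists almost everywhere, and
\begin{equation}\label{eq:birkhoff}
|\phi_{s}|\leq K,\qquad \int_{X_{s}}\phi_{s}\,dx\,dy=\int_{X_{s}}\psi_{s}\,dx\,dy=F(s).
\end{equation}
The function $\phi_{s}$ need not be constant, since we do not assume that the flow is ergodic.

\subsection{Separation of variables}

The reduction of a confocal billiard to linear flows is found in \cite{DR1}, see also \cite{FSU,Fr}. We give a version that covers all three families. After a similarity, we use the following conformal coordinates $(u,v)$, in which $|dz|^{2}=(f(u)+g(v))(du^{2}+dv^{2})$.
\[
\begin{array}{c|c|c|c|c}
 & z & f(u) & g(v) & \text{range}\\ \hline
\text{(E)} & \cosh(u+iv) & \sinh^{2}u & \sin^{2}v & u\geq0,\ 0\leq v\leq\pi/2\\
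\text{(P)} & (u+iv)^{2}/2 & u^{2} & v^{2} & u\geq0,\ v\geq0\\
\text{(C)} & e^{u+iv} & e^{2u} & 0 & u\in\mathbb{R},\ 0\leq v\leq2\pi
\end{array}
\]
In cases (E) and (P), these coordinates cover a quadrant and a half-plane respectively. We extend them to the plane by reflection in the axes of the conics.

We parametrize a line by the time $\tau$ such that $|dz|=(f+g)\,d\tau$. By the Maupertuis principle, $2u_{\tau\tau}=f'(u)$ and $2v_{\tau\tau}=g'(v)$. Hence there is a constant $\lambda$ such that
\begin{equation}\label{eq:sep}
u_{\tau}^{2}=f(u)-\lambda,\qquad v_{\tau}^{2}=g(v)+\lambda.
\end{equation}
The caustic is $\{f=\lambda\}$ if $\lambda>0$ and $\{g=-\lambda\}$ if $\lambda<0$. A reflection in a coordinate curve changes the sign of one of $u_{\tau},v_{\tau}$ and preserves the other, so it preserves $\lambda$.

The perpendicular $\Delta=\{u=v\}$ of case (P) is the only curve of the three families that is not made of coordinate curves. We remove it by unfolding. Let $\iota$ be the reflection in $\Delta$, and consider $\Omega$ and $\iota(\Omega)$ as two disjoint sheets. A trajectory that hits a side contained in $\Delta$ continues straight ahead on the other sheet. The constant $\lambda$ is preserved in this unfolded table. Applying $\iota$ to the second sheet gives back a billiard trajectory of $\Omega$ with the same length. In case (P), we always work in the unfolded table.

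\subsection{Level surfaces}

We choose a grid of values $u_{0}<u_{1}<\dots$ and $v_{0}<v_{1}<\dots$, finite in number, that covers the table. Here $v_{0}=0$, and $u_{0}=0$ except in case (C), where $u_{0}=-\infty$. The last $v_{j}$ is $\pi/2$ in case (E) and $2\pi$ in case (C). We require that every corner be a vertex of the grid and that every side not contained in $\Delta$ lie on the grid. In case (P), we also take $u_{i}=v_{i}$.

The grid cuts the table into finitely many \textit{cells}. A cell of type $(i,j)$ is parametrized by $[u_{i-1},u_{i}]\times[v_{j-1},v_{j}]$. In case (P), a side contained in $\Delta$ cuts some cells of type $(i,i)$ along their diagonal. Each half-cell of $\Omega$ and its mirror image in $\iota(\Omega)$ then form one full cell of the unfolded table.

We call the numbers $\xi_{i}=f(u_{i})$ and $\zeta_{j}=-g(v_{j})$ \textit{exceptional}. They satisfy $\zeta_{j}\leq0=\xi_{0}<\xi_{1}<\dots$. Let $J$ be a compact interval of values taken by $\lambda$ in the table, with nonempty interior and with no exceptional value. For $\lambda\in J$, we set
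\[
a_{i}(\lambda)=\int_{\substack{u_{i-1}<u<u_{i}\\ f(u)>\lambda}}\frac{du}{\sqrt{f(u)-\lambda}},
\qquad
b_{j}(\lambda)=\int_{\substack{v_{j-1}<v<v_{j}\\ g(v)>-\lambda}}\frac{dv}{\sqrt{g(v)+\lambda}}.
\]
Each of these functions is either positive or identically zero on $J$. We discard the indices for which it is zero.

Consider a cell of type $(i,j)$ and one of the four choices of signs for $(u_{\tau},v_{\tau})$. With these signs, the functions
\[
x=\pm\int\frac{du}{\sqrt{f(u)-\lambda}},\qquad y=\pm\int\frac{dv}{\sqrt{g(v)+\lambda}}
\]
map the part $\{f\geq\lambda,\ g\geq-\lambda\}$ of the cell onto a rectangle of width $a_{i}(\lambda)$ and height $b_{j}(\lambda)$. By \eqref{eq:sep}, the motion in this rectangle is $x_{\tau}=y_{\tau}=1$.

A trajectory that reaches the interior of the right side of a rectangle enters the next cell, or is reflected, or touches the caustic and turns back. In all three cases $v$ and $v_{\tau}$ are unchanged. The trajectory therefore enters, at the same height, the left side of a rectangle with the same index $j$. This rectangle depends only on the first one. By time reversal, we obtain a bijection between right sides and left sides. Top and bottom sides are paired in the same way, with the same index $i$.

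Gluing the rectangles by these translations gives a finite union of closed translation surfaces. The gluing pattern does not depend on $\lambda\in J$. We select a connected component, cut each rectangle along a diagonal, and apply the shear $(x,y)\mapsto(x,y-x)$. We call the resulting family $(X_{\lambda})_{\lambda\in J}$ a \textit{level curve} of the table. The functions $a_{i}$ and $b_{j}$ are analytic on $J$ (see Lemma \ref{lem:branch}), so it is a $C^{1}$ curve of translation surfaces.

\begin{prop}\label{prop:level}
Let $(X_{\lambda})_{\lambda\in J}$ be a level curve with $n_{ij}$ rectangles of type $(i,j)$. Its flux is
\begin{equation}\label{eq:flux}
F=\sum_{i,j}n_{ij}\,(a_{i}b_{j}'-a_{i}'b_{j}).
\end{equation}
A closed leaf of length $\ell$ in a horizontal cylinder of $X_{\lambda}$ gives a periodic trajectory of $\Omega$ of length at most $\ell\sup_{\Omega}(f+g)$.
\end{prop}

\begin{proof}
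In the coordinates of a rectangle before the shear, $\beta_{\lambda}=dy-dx$. The identification of the rectangles for different values of $\lambda$ is affine, so $\dot\beta_{\lambda}=(b_{j}'/b_{j})\,dy-(a_{i}'/a_{i})\,dx$. Hence $\dot\beta_{\lambda}\wedge\beta_{\lambda}=(b_{j}'/b_{j}-a_{i}'/a_{i})\,dx\wedge dy$, which gives \eqref{eq:flux}.

The horizontal flow of $X_{\lambda}$ is the billiard flow in the time $\tau$, and $|dz|=(f+g)\,d\tau$. A leaf that avoids $\Sigma$ avoids the vertices of the grid, hence the corners of the table. It meets the sides transversally because $\lambda$ is not exceptional.
\end{proof}

\section{Horizontal cylinders along a curve}

In this section, $(X_{s})_{s\in J}$ is any $C^{1}$ curve of translation surfaces.

\subsection{Closing lemma}

We start from a long and nearly horizontal cylinder of $X_{s}$ and move $s$ until its holonomy is horizontal. The cylinder is thin, so a singularity could cross it on the way. We will show that the deformation acts on the cylinder almost like a linear shear. The following criterion then shows that the cylinder survives.

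\begin{lem}\label{lem:annulus}
Let $\mathcal{A}\subset S\setminus\Sigma$ be a compact annulus on which $\beta_{s}$ has a primitive $Y$. Suppose that $Y\leq p$ on one boundary component and $Y\geq q$ on the other, with $p<q$. Then $X_{s}$ has a horizontal cylinder of height at least $q-p$ whose core curve is homotopic, up to orientation, to that of $\mathcal{A}$.
\end{lem}

\begin{proof}
The set $Y^{-1}((p,q))$ lies in the interior of $\mathcal{A}$, where $Y$ is a local vertical coordinate of $X_{s}$. The level set $\{Y=(p+q)/2\}$ is thus a nonempty compact one-dimensional manifold, and it contains a closed horizontal leaf $\gamma$. The vertical segments through $\gamma$ meet neither $\partial\mathcal{A}$ nor $\Sigma$ as long as $p<Y<q$. They sweep out an annulus of closed leaves of height $q-p$. Finally, $\gamma$ is a simple closed curve of $\mathcal{A}$ with $\int_{\gamma}\alpha_{s}\neq0$, so it is a core curve of $\mathcal{A}$.
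\end{proof}

Let $C$ be a cylinder of $X_{s}$ with core curve $\gamma$ and holonomy $(\ell,h)$, where $\ell>0$. We identify its universal cover with the strip
\[
\widetilde{C}=\{(x,y):\ 0<y-hx/\ell<w\},\qquad w=\area(C)/\ell.
\]
The part $0\leq x\leq\ell$ is a fundamental domain. We denote by $\Psi$ the primitive of $\dot\beta_{s}$ on $\widetilde{C}$ that vanishes at $(0,w/2)$. It is $K$-Lipschitz. We also set
\[
\kappa=\frac{1}{\ell}\int_{\gamma}\dot\beta_{s}.
\]

\begin{lem}\label{lem:linear}
Fix $s\in J$ and positive numbers $\kappa_{0},A_{0},L$. Let $Z=\{|\phi_{s}|\geq\kappa_{0}\}$. Consider a sequence of cylinders $C_{n}$ of $X_{s}$, with holonomies $(\ell_{n},h_{n})$, such that
\[
\ell_{n}\to+\infty,\qquad \ell_{n}|h_{n}|\leq L^{2},\qquad \area(C_{n}\cap Z)\geq A_{0}.
\]
Then $\liminf|\kappa_{n}|\geq\kappa_{0}$, and $\Psi_{n}(x,y)=\kappa_{n}x+o(\ell_{n})$ uniformly on the fundamental domain.
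\end{lem}

\begin{proof}
For $t\in\mathbb{R}$, let $\Gamma_{n}(t)=\Psi_{n}(t\ell_{n},\,th_{n}+w_{n}/2)/\ell_{n}$. We have $\Gamma_{n}(0)=0$ and $\Gamma_{n}(1)=\kappa_{n}$, and $\Gamma_{n}$ is $2K$-Lipschitz for large $n$. On the whole strip,
\begin{equation}\label{eq:core}
|\Psi_{n}(x,y)-\ell_{n}\Gamma_{n}(x/\ell_{n})|\leq Kw_{n}\longrightarrow0.
\end{equation}
By the Arzel\`a--Ascoli theorem, it is enough to prove that every locally uniform limit $\Gamma$ of a subsequence of $(\Gamma_{n})$ is linear, with a slope of modulus at least $\kappa_{0}$. We pass to such a subsequence.

Let $\eta=A_{0}/(4L^{2})$. Along a horizontal segment of length $\eta\ell_{n}$, the function $y-h_{n}x/\ell_{n}$ varies by $\eta|h_{n}|\leq A_{0}/(4\ell_{n})$. We remove from $C_{n}$ a band of vertical thickness $A_{0}/(4\ell_{n})$ along each boundary component, and call the remaining annulus $C_{n}'$. A horizontal segment of length $\eta\ell_{n}$ that starts in $C_{n}'$ stays in $C_{n}$. The two bands have total area $A_{0}/2$, so $\area(C_{n}'\cap Z)\geq A_{0}/2$.

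Let $I(z,\tau)$ be the integral of $\psi_{s}$ along the horizontal segment of length $\tau$ that starts at $z$. For almost every $z$ we have $I(z,\tau)/\tau\to\phi_{s}(z)$, and therefore
\[
\sup_{0\leq t\leq\eta}\Bigl|\frac{I(z,t\ell_{n})}{\ell_{n}}-t\phi_{s}(z)\Bigr|\longrightarrow0.
\]
This convergence also holds in measure. Hence there are sets $G_{n}\subset X_{s}$, whose complements have area tending to zero, on which the supremum tends to zero uniformly. Let $z_{n}\in G_{n}\cap C_{n}'$ have a lift with abscissa $t_{n}\ell_{n}$. For $0\leq t\leq\eta$, the number $I(z_{n},t\ell_{n})$ is an increment of $\Psi_{n}$, and \eqref{eq:core} gives
\begin{equation}\label{eq:increment}
\Gamma_{n}(t_{n}+t)-\Gamma_{n}(t_{n})=t\,\phi_{s}(z_{n})+o(1).
\end{equation}

Fix $t_{*}\in\mathbb{R}$. For $0<\epsilon<1$, the points of $C_{n}'$ with a lift of abscissa between $t_{*}\ell_{n}$ and $(t_{*}+\epsilon)\ell_{n}$ form a set of area at least $\epsilon A_{0}/2$. This set meets $G_{n}$ for large $n$. We can thus choose $z_{n}$ so that $t_{n}\to t_{*}$. By \eqref{eq:increment}, $\Gamma$ is affine on $[t_{*},t_{*}+\eta]$. Since $t_{*}$ is arbitrary and $\Gamma(0)=0$, the function $\Gamma$ is linear.

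Finally, for large $n$ we can choose $z_{n}\in G_{n}\cap C_{n}'\cap Z$, with $t_{n}\in[0,1]$. By \eqref{eq:increment}, $\phi_{s}(z_{n})$ converges to the slope of $\Gamma$. This slope therefore has modulus at least $\kappa_{0}$.
\end{proof}

\begin{defn}
A horizontal cylinder of $X_{s}$, with core curve $\gamma$ and circumference $\ell$, is \textit{$\delta$-transverse} if its area is at least $\delta$ and $|\int_{\gamma}\dot\beta_{s}|\geq\delta\ell$.
\end{defn}

The closing lemma takes the form of Dirichlet's approximation theorem.

\begin{prop}\label{prop:closing}
Suppose that the flux vanishes nowhere on $J$. There are $\delta,D>0$ with the following property. For every interior point $s$ of $J$ and every $T$ larger than some $T_{0}(s)$, there are $s'\in J$ and a $\delta$-transverse cylinder of $X_{s'}$ whose circumference $\ell'$ satisfies
\[
\ell'\leq T,\qquad |s-s'|\leq\frac{D}{\ell'T}.
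\]
\end{prop}

\begin{proof}
Let $F_{0}>0$ be the minimum of $|F(s)|/\area(X_{s})$ on $J$, and let $\kappa_{0}=F_{0}/(1+K)$. We have $\kappa_{0}<1$ by \eqref{eq:birkhoff}. Let $L$ be the maximum over $J$ of the bound of Theorem \ref{thm:Vo} for $\epsilon=\kappa_{0}/2$. We set
\[
A_{0}=\frac{\kappa_{0}}{6m}\min_{s\in J}\area(X_{s}),\qquad
\delta=\min\Bigl(\frac{A_{0}}{3},\frac{\kappa_{0}}{2}\Bigr),\qquad
D=\frac{5L^{2}}{\kappa_{0}}.
\]

Fix $s$ and let $Z=\{|\phi_{s}|\geq\kappa_{0}\}$. By \eqref{eq:birkhoff}, $F_{0}\area(X_{s})\leq\kappa_{0}\area(X_{s})+K\area(Z)$. Hence $\area(Z)\geq\kappa_{0}\area(X_{s})$. We apply Theorem \ref{thm:Vo} to the image of $X_{s}$ under $(x,y)\mapsto(2Lx/T,\,Ty/(2L))$. We obtain at most $3m$ cylinders, which cover a part of $Z$ of area at least $\kappa_{0}\area(X_{s})/2$. One of them is thus a cylinder $C$ of $X_{s}$, with core curve $\gamma$ and holonomy $(\ell,h)$, such that
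\[
\area(C\cap Z)\geq A_{0},\qquad 0\leq\ell\leq T/2,\qquad |h|\leq2L^{2}/T.
\]
In particular, $\ell|h|\leq L^{2}$.

If $h=0$, then $\phi_{s}$ equals $\kappa$ on $C$. So $C$ is $\delta$-transverse and we take $s'=s$.

It remains to consider a sequence of values of $T$ tending to infinity for which $h\neq0$. The asymptotic notation below refers to this sequence. Since $h\to0$ and $X_{s}$ has finitely many cylinders of bounded circumference, we have $\ell\to\infty$. Lemma \ref{lem:linear} applies.

Let $P(\sigma)=\int_{\gamma}\beta_{\sigma}$ and $r=2|h|/(\kappa_{0}\ell)$. We have $P(s)=h$ and $r\to0$. Hence $[s-r,s+r]\subset J$ for large $T$, and $P'=\kappa\ell+o(\ell)$ uniformly on this interval. In particular $|P'|\geq3\kappa_{0}\ell/4$ there. It follows that $P(s')=0$ for some $s'$ with $|s'-s|\leq r$. The form $\beta_{s'}$ then has a primitive $Y$ on $C$.

The form $\beta_{s'}-\beta_{s}-(s'-s)\dot\beta_{s}$ has norm $o(r)$. We integrate it on the fundamental domain, whose diameter is $O(\ell)$, and along $\gamma$. For a suitable additive constant in $Y$, Lemma \ref{lem:linear} gives
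\begin{align*}
Y(x,y)&=y+(s'-s)\kappa x+o(r\ell),\\
0=P(s')&=h+(s'-s)\kappa\ell+o(r\ell).
\end{align*}
Since $w\geq A_{0}/\ell$ and $|h|\leq L^{2}/\ell$, we have $r\ell=2|h|/\kappa_{0}=O(w)$. Subtracting $x/\ell$ times the second line from the first, we obtain
\[
Y(x,y)=y-hx/\ell+o(w),
\]
uniformly on $C$.

For large $T$, Lemma \ref{lem:annulus} therefore applies to $X_{s'}$ and the annulus $\{w/8\leq y-hx/\ell\leq7w/8\}$, with $p=w/4$ and $q=3w/4$. It provides a horizontal cylinder of $X_{s'}$ of height at least $w/2$ and of circumference
\[
\ell'=\Bigl|\int_{\gamma}\alpha_{s'}\Bigr|=\ell+o(\ell).
\]
For large $T$, its area is at least $A_{0}/3$ and $|P'(s')|\geq\kappa_{0}\ell'/2$, so it is $\delta$-transverse. Moreover $\ell'\leq T$ and $|s-s'|\leq4L^{2}/(\kappa_{0}\ell T)\leq D/(\ell'T)$.
\end{proof}

\subsection{Quadratic lower bound}

As in the work of Masur \cite{Ma2} and Vorobets \cite{Vo} on a fixed surface, the lower bound comes from a covering argument and an upper bound. We only need the upper bound for $\delta$-transverse cylinders.

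\begin{lem}\label{lem:upper}
For every $\delta>0$ there is $B>0$ such that, for every $R>0$, there are at most $BR^{2}$ pairs $(s,C)$ where $s\in J$ and $C$ is a $\delta$-transverse cylinder of $X_{s}$ with circumference in $[R,2R]$.
\end{lem}

\begin{proof}
We may assume $R\geq\ell_{0}/2$, since otherwise there is no such pair. Choose $0<\epsilon<\delta/(12K)$ so small that $\|\dot\beta_{\sigma}-\dot\beta_{s}\|_{s}<\delta$ whenever $|\sigma-s|\leq4\epsilon/\ell_{0}^{2}$. We cut $J$ into $O(R^{2})$ intervals of length at most $\epsilon/R^{2}$ and bound the number of pairs in each of them.

Let $(s_{1},C_{1})$ and $(s_{2},C_{2})$ be two pairs with parameters in the same interval. Suppose that the middle thirds of $C_{1}$ and $C_{2}$ have a common point in $S$. Let $\gamma$ be the closed leaf of $C_{1}$ through this point. The form $\beta_{s_{1}}$ vanishes along $\gamma$, so the integral of $\beta_{s_{2}}$ on any arc of $\gamma$ has modulus at most
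\[
K|s_{2}-s_{1}|\cdot2R\leq\frac{2K\epsilon}{R}<\frac{\delta}{6R}.
\]
This is less than a third of the height of $C_{2}$. Hence $\gamma$ stays in $C_{2}$, where $\beta_{s_{2}}$ is exact. The function $P(\sigma)=\int_{\gamma}\beta_{\sigma}$ thus vanishes at $s_{1}$ and at $s_{2}$. By the transversality of $C_{1}$ and the choice of $\epsilon$, its derivative does not vanish on the interval. So $s_{1}=s_{2}$, and then $C_{1}=C_{2}$.

Distinct pairs in one interval therefore have disjoint middle thirds. In the metric of a fixed surface of the curve, each middle third has area at least $\delta/(3K^{2})$. Their number is bounded independently of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Take $\delta$ and $D$ from Proposition \ref{prop:closing}, and $B$ from Lemma \ref{lem:upper}. Let $N(T)$ be the number of pairs $(s,C)$ where $C$ is a $\delta$-transverse cylinder of $X_{s}$ of circumference $\ell\leq T$. To each pair we attach the interval of center $s$ and radius $D/(\ell T)$. Every interior point of $J$ lies in one of these intervals when $T$ is large enough. By Fatou's lemma, their total length is at least $|J|/2$ for large $T$.

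Let $\epsilon=|J|/(8BD)$ and $R_{k}=2^{-k}\epsilon T$. By Lemma \ref{lem:upper}, the intervals with $\ell\leq\epsilon T$ have total length at most
\[
\sum_{k\geq1}BR_{k}^{2}\cdot\frac{2D}{R_{k}T}=2BD\epsilon=\frac{|J|}{4}.
\]
Each of the other intervals has length at most $2D/(\epsilon T^{2})$. Hence $N(T)\geq\epsilon|J|T^{2}/(8D)$. A given parameter occurs in at most $3m$ pairs, and the theorem follows.
\end{proof}

\subsection{Limits of closed leaves}

On a fixed surface, limit sets of cylinders with converging directions are described by Aulicino \cite{Au} and Tahar \cite[Lemma 4.2]{Ta}. We need the simplest case of their argument, with the surface allowed to move.

\begin{lem}\label{lem:limit}
Suppose that $X_{s}$ has no horizontal saddle connection, and let $U$ be a nonempty open subset of $S$. For every $s'$ close enough to $s$, every closed horizontal leaf of $X_{s'}$ meets $U$.
\end{lem}

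\begin{proof}
Otherwise there are $s_{n}\to s$ and closed horizontal leaves $\gamma_{n}:\mathbb{R}\to S\setminus U$ of $X_{s_{n}}$, parametrized by the flow. They are $K$-Lipschitz in the metric of $X_{s}$, so a subsequence converges locally uniformly to a path $\gamma:\mathbb{R}\to S\setminus U$. On every interval $[t_{1},t_{2}]$, the integrals of $\alpha_{s}$ and $\beta_{s}$ along $\gamma$ are $t_{2}-t_{1}$ and $0$. Thus $\gamma$ is constant on no interval, and outside $\Sigma$ it follows the horizontal flow of $X_{s}$. Two visits to $\Sigma$ would give a horizontal saddle connection. Hence $\gamma$ contains an infinite half-leaf. This half-leaf is dense, which is a contradiction.
\end{proof}

\section{Flux and periodic trajectories of confocal tables}

\subsection{The outermost conic}

We return to the notation of Section 3.4. Independence properties of the functions $a_{i}$ and $b_{j}$ also enter the treatment of nibbled ellipses in \cite{Fr}. Here we rely on one observation. In the complex $\lambda$-plane, the outermost conic reached by a level surface creates a branch point that no other term can cancel.

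Let $\mathbb{H}$ be the upper half-plane. For a real number $\mu$, let $\mathcal{O}_{\mu}$ be the algebra of holomorphic functions on $\mathbb{H}$ that extend holomorphically to a neighborhood of $\mu$. It is stable under differentiation.

\begin{lem}\label{lem:branch}
The functions $a_{i}$ and $b_{j}$ are analytic on $J$ and continue analytically to $\mathbb{H}$. Let $k$ be an index with $a_{k}>0$ on $J$, and let $\mu=\xi_{k}$. Then all the $b_{j}$, and the $a_{i}$ with $i<k$, belong to $\mathcal{O}_{\mu}$. Moreover, there is $H\in\mathcal{O}_{\mu}$ with $H(\mu)\neq0$ such that
\[
a_{k}-\sqrt{\mu-\lambda}\,H\in\mathcal{O}_{\mu}.
\]
\end{lem}

\begin{proof}
Let $Q(\xi)$ be $\xi(1+\xi)$, $\xi$ or $\xi^{2}$ in cases (E), (P) and (C) respectively. The substitutions $\xi=f(u)$ and $\xi=-g(v)$ give
\[
a_{i}=\frac12\int_{\max(\lambda,\xi_{i-1})}^{\xi_{i}}\frac{d\xi}{\sqrt{Q(\xi)(\xi-\lambda)}},
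\qquad
b_{j}=\frac12\int_{\zeta_{j}}^{\min(\lambda,\zeta_{j-1})}\frac{d\xi}{\sqrt{Q(\xi)(\xi-\lambda)}}.
\]
The second formula holds in cases (E) and (P). In case (C), we have $\lambda>0$ and $b_{j}=(v_{j}-v_{j-1})/\sqrt{\lambda}$, which belongs to $\mathcal{O}_{\mu}$ because $\mu>0$.

Fix a branch of $\sqrt{Q}$ on $\mathbb{H}$ and a branch of the square root on the lower half-plane. For $\lambda\in\mathbb{H}$ and $p\in\mathbb{R}$, with $p\neq0$ in case (C), we integrate along the segment $[\lambda,p]$ and set
\begin{equation}\label{eq:G}
G_{p}(\lambda)=\int_{\lambda}^{p}\frac{d\xi}{\sqrt{Q(\xi)}\sqrt{\xi-\lambda}}
=\sqrt{p-\lambda}\int_{0}^{1}\frac{dt}{\sqrt{t}\,\sqrt{Q(\lambda+t(p-\lambda))}}.
\end{equation}
This function is holomorphic on $\mathbb{H}$.

We claim that $G_{p}\in\mathcal{O}_{\nu}$ for every real $\nu\neq p$ with $Q(\nu)\neq0$. For $\lambda\in\mathbb{H}$ near $\nu$, Cauchy's theorem allows us to replace $[\lambda,p]$ by the two segments $[\lambda,\nu+i]$ and $[\nu+i,p]$. The integral on the first one is given by \eqref{eq:G} with $\nu+i$ in place of $p$. It is holomorphic in $\lambda$ near $\nu$, since $\sqrt{Q}$ extends holomorphically across $\nu$. The second segment is fixed and does not contain $\nu$, so its integral is also holomorphic near $\nu$. This proves the claim.

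By Cauchy's theorem again, $G_{p}-G_{p'}$ is the integral along the real segment $[p',p]$. Letting $\lambda$ tend to $J$, we see that $a_{i}$ is a nonzero constant multiple of $G_{\xi_{i}}$ or of $G_{\xi_{i}}-G_{\xi_{i-1}}$. In cases (E) and (P), $b_{j}$ is likewise a multiple of $G_{\zeta_{j}}$ or of $G_{\zeta_{j}}-G_{\zeta_{j-1}}$.

The zeroes of $Q$ are exceptional values, so the claim applies to every $\nu\in J$. This proves the first assertion. The claim also applies to $\nu=\mu$, unless $p=\mu$. For $p=\mu$, the last integral in \eqref{eq:G} belongs to $\mathcal{O}_{\mu}$ and takes the value $2/\sqrt{Q(\mu)}$ at $\mu$. The other assertions follow.
\end{proof}

\begin{prop}\label{prop:twist}
Let $(X_{\lambda})_{\lambda\in J}$ be a level curve of a confocal table. Its flux has finitely many zeroes, and $X_{\lambda}$ has a horizontal saddle connection for at most countably many $\lambda$.
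\end{prop}

\begin{proof}
Let $k$ be the largest index such that $n_{kj}>0$ for some $j$. Take $\mu$ and $H$ from Lemma \ref{lem:branch}, and set
\[
V=\sqrt{\mu-\lambda}\,H,\qquad W=\sum_{j}n_{kj}b_{j}.
\]
The function $W$ belongs to $\mathcal{O}_{\mu}$ and is positive on $J$. It therefore has a finite integer order of vanishing $d\geq0$ at $\mu$. By \eqref{eq:flux} and Lemma \ref{lem:branch},
\[
F-(VW'-V'W)\in\mathcal{O}_{\mu}.
\]
Now $VW'-V'W=VW\,(W'/W-V'/V)$, and the last factor has a simple pole at $\mu$ with residue $d-\frac12\neq0$. So $|VW'-V'W|$ is equivalent to a positive multiple of $|\lambda-\mu|^{d-1/2}$ as $\lambda\to\mu$. The exponent is not an integer, hence $F\notin\mathcal{O}_{\mu}$. In particular $F$ is not identically zero. Being analytic on $J$, it has finitely many zeroes there.

A horizontal saddle connection of $X_{\lambda}$ runs from a corner of a rectangle to a corner of a rectangle. The time between two successive visits to the left or right sides of the rectangles is one of the $a_{i}$. For the top and bottom sides, it is one of the $b_{j}$. Computing the total time in both ways gives a relation
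\[
\sum_{i}p_{i}a_{i}(\lambda)=\sum_{j}q_{j}b_{j}(\lambda),
\]
where the coefficients are nonnegative integers and some $p_{i}$ is positive. Let $k$ now be the largest index with $p_{k}>0$. If the relation held on all of $J$, then $a_{k}$ would belong to $\mathcal{O}_{\xi_{k}}$, contrary to Lemma \ref{lem:branch}. So each relation has finitely many solutions in $J$, and there are countably many relations.
\end{proof}

\subsection{Density of periodic trajectories}

We can now combine Proposition \ref{prop:twist} with the results of Section 4.

\begin{proof}[Proof of Theorem \ref{thm:main}]
At a point in the interior of a cell, a unit vector that makes an angle $\vartheta$ with the $u$-direction has $\lambda=f-(f+g)\cos^{2}\vartheta$. Hence $\mathcal{U}$ contains a vector based in the interior of a cell, and off $\Delta$ in case (P), for which $u_{\tau}v_{\tau}\neq0$ and $\lambda$ is not exceptional.

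This vector corresponds to an interior point of a rectangle of some level curve $(X_{\lambda})_{\lambda\in J}$. Near it, the unit vector depends continuously on the parameter $\lambda$ and on the point of $S$. After shrinking $J$, there is thus a nonempty open set $U\subset S$ such that all the points of $J\times U$ correspond to vectors of $\mathcal{U}$.

By Proposition \ref{prop:twist}, there is an interior point $\lambda_{0}$ of $J$ such that $F(\lambda_{0})\neq0$ and $X_{\lambda_{0}}$ has no horizontal saddle connection. By Lemma \ref{lem:limit}, there is a compact interval $J_{0}\subset J$ around $\lambda_{0}$ on which the flux does not vanish and every closed horizontal leaf meets $U$.

We apply Theorem \ref{thm:curve} to $J_{0}$, with the bound $T/\sup_{\Omega}(f+g)$ on circumferences. By Proposition \ref{prop:level}, there is $c>0$ such that, for large $T$, at least $cT^{2}$ values of $\lambda\in J_{0}$ carry a periodic trajectory of length at most $T$ through $\mathcal{U}$. Since $0\notin J_{0}$, these values have the same sign. The caustics are therefore distinct, even up to the mirror symmetry of case (P).
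\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
A polynomially integrable planar billiard with piecewise $C^{2}$ boundary, not all of whose sides are straight, is bounded by curves of one of the families (E), (P), (C), see \cite[Definition 1.11 and Theorem 1.21]{Gl}. Theorem \ref{thm:main} then applies.

Suppose now that the table is a polygon. By a theorem of Bolotin (\cite{Bo}, see \cite[Theorem 1.22]{Gl}), the integral can be chosen to be a polynomial in the velocity and the angular momentum. It is then a nonconstant analytic function on the space of oriented lines. It is invariant under the reflection in each side on an open set of lines, hence everywhere.

The group generated by these reflections contains a nontrivial translation. Indeed, the lines carrying the sides of a bounded polygon are not all concurrent. Either two of them are parallel, or they give two nontrivial rotations with distinct centers, whose commutator is a nontrivial translation. Invariance under all the powers of this translation forces the polynomial to be independent of the angular momentum. We are left with a nonconstant analytic function of the direction that is invariant under the linear parts of the reflections. These linear parts therefore generate a finite group, that is, the polygon is rational. Periodic trajectories are then dense by \cite{BGKT}, see also \cite[Theorem 1.7]{Vo}.
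\end{proof}

The exponent in Theorem \ref{thm:main} cannot be increased. In the unit disk, the periodic caustics are the circles of radius $\cos(\pi p/q)$, with trajectories of length $2q\sin(\pi p/q)$. A relatively compact open subset of the phase space is met by only $O(T^{2})$ of these families with length at most $T$. We do not prove a matching upper bound for general tables. The hypothesis on the flux in Theorem \ref{thm:curve} cannot be removed either, as one sees by moving a marked point on a torus whose horizontal flow is minimal.

\end{document}
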